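\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.35cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Sharp Rates for Global Regularity in Optimal Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global \(W^{2,p}\) estimates for quadratic optimal transport between bounded convex domains when the logarithms of the densities have mean oscillation at most \(c(n)/p\) on small convex sets. The order \(1/p\) is optimal, and the densities may be discontinuous, unbounded or degenerate. Under a square Dini condition the optimal map has modulus of continuity \(r\exp(C\sqrt{\log(1/r)})\). This is optimal in every dimension \(n\ge3\), already for constant densities. In the plane, constant densities lose only a power of \(\log(1/r)\). The main tool is a monotonicity formula whose dissipation is a relative entropy.
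\end{abstract}

\maketitle

\section{Introduction}

Consider two bounded open convex sets \(\Omega,\Omega^*\subset\R^n\), \(n\ge2\), carrying probability measures \(\mu=f\dd x\) and \(\nu=g\dd y\) with \(\log f\in L^1(\Omega)\) and \(\log g\in L^1(\Omega^*)\). By Brenier's theorem \cite{Brenier} there are Legendre dual convex potentials \(u,v\) with
\[
 (Du)_\#\mu=\nu,\qquad (Dv)_\#\nu=\mu .
\]
Write \(\phi_K=\fint_K\phi\) for a Lebesgue average, and \(d(x)=\operatorname{dist}(x,\partial\Omega)\). We measure the densities by \(\omega=\omega_f+\omega_g\), where
\[
 \omega_f(r)=\sup\Bigl\{\fint_K|\log f-(\log f)_K|:\ K\subset\Omega\text{ open and convex},\ \diam K\le r\Bigr\}
\]
and \(\omega_g\) is defined in the same way on \(\Omega^*\).

For densities between two positive constants, Caffarelli \cite{CafMap,CafBdry} proved that \(Du\) is H\"older continuous up to the boundary, and Savin--Yu \cite{SY1} proved that \(u\in W^{2,1+\eps}(\Omega)\). Jhaveri--Savin \cite{JS} extended the H\"older estimate to doubling measures. Interior \(W^{2,p}\) estimates for large \(p\) hold when the densities have small oscillation \cite{CafW2p}; Huang \cite{Huang} treated data of VMO type. Wang's examples \cite{Wang} show that smallness is needed. For the problem of how \(p\) depends on the oscillation, see \cite[Section~5.2]{DF}. In the plane, the exact interior exponent was recently found by Lu--Yan--Yu--Zhou \cite{LYYZ}.

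Higher boundary regularity on sufficiently smooth convex domains is due to Delano\"e \cite{Del}, Caffarelli \cite{CafBdry2}, Urbas \cite{Urbas} and Chen--Liu--Wang \cite{CLiuW}. On arbitrary convex domains, \(C^{1,1-\eps}\) and \(W^{2,p}\) regularity was obtained by Savin--Yu \cite{SY2} for constant densities in the plane, by Collins--Tong \cite{CT} for positive Dini densities, and by Chen--Li--Wang \cite{CLW} for positive continuous densities. The last two proofs combine a monotonicity formula with compactness, and give no explicit rate. The \(C^{1,1}\) estimate can fail; Collins--Firester--Tong \cite{CFT} relate this failure to degenerations of tangent cones.

Our first result removes the continuity of the densities, as well as their upper and lower bounds.

\begin{theorem}\label{thmA}
There is \(\eps_n>0\), depending only on \(n\), with the following property. If \(p\ge1\) and \(\omega(r_0)\le\eps_n/p\) for some \(r_0\in(0,1]\), then
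\[
 u\in W^{2,p}(\Omega),\qquad v\in W^{2,p}(\Omega^*).
\]
The \(L^p\) norms of \(D^2u\) and \(D^2v\) are bounded in terms of \(n,p,r_0\) and the inner and outer radii of the domains.
\end{theorem}

If \(\omega(0+)=0\), the conclusion holds for all \(p\). This contains the theorem of \cite{CLW}. It also covers densities proportional to \((1+|\log d|)^\beta\), \(\beta\in\R\), or to \(2+\sin\sqrt{1+|\log d|}\). Indeed, a positive concave function \(\rho\) on a convex set \(K\) satisfies \(|\{\rho<\theta\sup\rho\}|\le n\theta|K|\), so \(\log\rho\) has mean oscillation at most \(C(n)\).

The same observation shows that the order \(1/p\) is optimal. On the unit cube take \(g=1\) and \(f=(1-1/p)x_1^{-1/p}\), \(p>1\). Then \(\omega\le C(n)/p\), but \(u_{11}=f\notin L^p\). The examples in \cite{LYYZ} show that the order is optimal for densities bounded above and below as well. For \(n\ge3\) we know of no earlier proof of this order, even in the interior.

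The second result gives an explicit modulus in place of \(C^{1,1-\eps}\).

\begin{theorem}\label{thmB}
Suppose \(\omega(r_0)\le\eps_n\) for some \(r_0\in(0,1]\). If \(x,x'\in\overline\Omega\) and \(0<r=|x-x'|\le r_0/2\), then
\begin{equation}\label{modulus}
 |Du(x)-Du(x')|\le r\exp\Biggl(C\sqrt{\Bigl(1+\int_r^{r_0}\frac{\omega(s)^2}{s}\dd s\Bigr)\log\frac1r}\ \Biggr),
\end{equation}
where \(C\) depends only on \(n,r_0\) and the radii. If \(f,g\) are positive and H\"older continuous on the closed domains, then, with \(C\) depending also on \(f,g\),
\begin{equation}\label{hessian}
 \|D^2u(x)\|\le C\exp\bigl(C\sqrt{|\log d(x)|}\bigr)\qquad(x\in\Omega).
\end{equation}
\end{theorem}

Thus \(\int_0\omega(s)^2\dd s/s<\infty\) gives the modulus \(r\exp(C\sqrt{\log(1/r)})\). One might expect a log-Lipschitz bound, at least for constant densities. The third result shows that this is far from true when \(n\ge3\), and that the plane is exceptional.

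\begin{theorem}\label{thmC}
Let the densities be constant.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item Let \(n\ge3\). There are \(c>0\), pairs of convex domains \((\Omega_k,\Omega^*)\) with uniform inner and outer radii and \(0\in\partial\Omega_k\), and nonzero points \(x^k\in\overline{\Omega_k}\) tending to \(0\), such that
\[
 |Du_k(x^k)-Du_k(0)|\ge|x^k|\exp\Bigl(c\sqrt{\log(1/|x^k|)}\Bigr).
\]
Moreover, for every nondecreasing function \(\gamma(s)=o(\sqrt s)\) there is a single pair of bounded convex domains for which
\[
 \limsup_{x\to0}\frac{|Du(x)-Du(0)|}{|x|\,e^{\gamma(\log(1/|x|))}}=\infty .
\]
\item Let \(n=2\). Then \(\|D^2u\|\le C(1+|\log d|)^{N_0}\) in \(\Omega\), where \(N_0\) is absolute and \(C\) depends only on the radii. For a suitable pair of triangles,
\[
 \limsup_{x\to0}\frac{|Du(x)-Du(0)|}{|x|\sqrt{\log(1/|x|)}}>0 .
\]
\end{enumerate}
\end{theorem}

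We do not determine the best values of \(\eps_n\) and \(N_0\), and we do not claim that \eqref{modulus} is optimal for each individual \(\omega\).

The main difficulty is to quantify how fast the sections can become eccentric. The argument has five steps.
\begin{itemize}[leftmargin=2.2em]
\item[(i)] \emph{An entropy formula.} With the potentials normalized at a point of the graph of \(Du\), we show that
\[
 \Phi(t)=\log\Bigl(t^{-n}\int_\Omega e^{-u/t}\dd x\int_{\Omega^*}e^{-v/t}\dd y\Bigr)
\]
is nonincreasing up to an error that is quadratic in \(\omega\). The idea of using a monotone quantity here is due to Collins--Tong \cite{CT}, and that of allowing non-summable errors to \cite{CLW}. For homogeneous functions on cones, \(\Phi\) is the Mahler type functional used variationally in \cite{CFT}.
\item[(ii)] \emph{The shape of sections.} The dissipation \(\cD\) of \(\Phi\) bounds the rate at which the rescaled sections become thin by \(C(\cD+\sqrt\cD)\). The Cauchy--Schwarz inequality then gives \eqref{modulus}. No blow-up limit is taken.
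\item[(iii)] \emph{Integrability.} We refine Caffarelli's perturbation argument \cite{CafW2p} to show that \(\log\|D^2u\|\) varies by \(O(\omega(r_0))\) on most of each small interior section. A stopping time argument of John--Nirenberg type, in the form of Str\"omberg \cite{Str}, gives Theorem~\ref{thmA}.
\item[(iv)] \emph{Lower bounds.} A flux inequality, akin to the moment map obstruction of \cite{CFT}, keeps \(\cD\) from being small on certain cones until the sections are very eccentric. But the total dissipation is bounded.
\item[(v)] \emph{The plane.} Here we use the classical complex structure of \(\det D^2u=1\) (see \cite{Jor}), together with the monotone rotation of the two boundary tangents.
\end{itemize}
Section~\ref{secpre} collects facts about the densities and the sections. The five steps occupy Sections~\ref{secmono}--\ref{secplane}, in this order.

\section{Preliminaries}\label{secpre}

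The constants \(c_n,C_n\) depend only on \(n\), while \(c,C\) may also depend on \(r_0\) and the radii. We assume throughout that
\[
 \omega(r_0)\le\eps,\qquad 0<\eps\le\eps_n<1,
\]
and we decrease \(\eps_n\) finitely many times. Each statement about \((\Omega,f,u)\) also holds for \((\Omega^*,g,v)\).

\begin{lemma}\label{weights}
Let \(K\subset\Omega\) be open and convex, and put \(a=\log f-(\log f)_K\). If \(\diam K\le r\le r_0\), then
\begin{equation}\label{JN}
 |\{x\in K:|a|>s\,\omega(r)\}|\le C_ne^{-c_ns}|K|\qquad(s>0).
\end{equation}
For every \(K\) and every measurable \(A\subset K\),
\begin{equation}\label{Ainfty}
 \fint_Ke^{5|a|}\le C,\qquad
 c\Bigl(\frac{|A|}{|K|}\Bigr)^2\le\frac{\mu(A)}{\mu(K)}\le C\Bigl(\frac{|A|}{|K|}\Bigr)^{1/2}.
\end{equation}
The constants in \eqref{Ainfty} depend only on \(n\) if \(\diam K\le r_0\).
\end{lemma}

\begin{proof}
By convexity, Lebesgue measure on the metric space \(K\) has doubling constant \(2^n\). The balls of this space are convex, and \(K\) is one of them. So \eqref{JN} is the John--Nirenberg inequality for doubling spaces \cite[Theorem~3.20]{BB}. It gives the first bound in \eqref{Ainfty} when \(\diam K\le r_0\).

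For general \(K\), take a maximal \(r_0/8\)-separated set \(\{z_i\}\subset K\). At most \(C\) sets \(K_i=K\cap B_{r_0/2}(z_i)\) occur, and they cover \(K\). If \(|z_i-z_j|\le r_0/4\), then \(|K_i\cap K_j|\ge c|K|\), so the averages of \(\log f\) on \(K_i\) and \(K_j\) differ by at most \(C\). Such pairs connect all indices, and the first bound follows. The other two follow from it, since \(\mu(A)^2\le|A|\int_Kf^2\) and \(|A|^2\le\mu(A)\int_Kf^{-1}\).
\end{proof}

As \(\mu(\Omega)=1\), the lemma gives \(\int_\Omega e^{5|\log f|}\le C\). It also shows that \(\mu\) is doubling, that is, \(\mu(E)\le C\mu(\frac12E)\) for ellipsoids \(E\) centered in \(\overline\Omega\). We may therefore use the following result of Caffarelli \cite{CafBdry} and Jhaveri--Savin \cite[Theorem~1.1 and Section~3]{JS}; see also \cite[Proposition~2.5]{CT}.

\begin{proposition}\label{classical}
For doubling measures on bounded convex domains, \(Du:\overline\Omega\to\overline{\Omega^*}\) is a \(C^{0,\alpha}\) homeomorphism with inverse \(Dv\). The extension \(\overline v(y)=\sup_{x\in\Omega}(x\cdot y-u(x))\) satisfies
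\[
 \overline v(y_0+\zeta)\le v(y_0)+Dv(y_0)\cdot\zeta+C|\zeta|^{1+\alpha}
 \qquad(y_0\in\overline{\Omega^*},\ |\zeta|\le1).
\]
The exponent \(\alpha\in(0,1)\) and the bounds depend only on \(n\), the doubling constants and the radii.
\end{proposition}

It suffices to prove our estimates for smooth densities. To see this, fix a probability density \(\rho\in C_c^\infty(\Omega)\) and define
\[
 \log f_\delta(x)=\int\log f\bigl((1-\delta)x+\delta z\bigr)\rho(z)\dd z .
\]
Then \(f_\delta\) is smooth and positive on \(\overline\Omega\), and \(\omega_{f_\delta}\le\omega_f\). H\"older norms of \(\log f\) do not increase either. We have \(\log f_\delta\to\log f\) in \(L^1\), and \(f_\delta\) is bounded in \(L^2\) by Jensen's inequality. Hence \(f_\delta\to f\) in \(L^1\). Treat \(g\) likewise and renormalize the masses. The potentials converge uniformly up to constants, and all our bounds pass to the limit.

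From now on, then, \(f,g\) are smooth and positive on the closed domains. By \cite{CafW2p,CafMap}, \(Du:\Omega\to\Omega^*\) is a smooth diffeomorphism and \(\det D^2u=f/g(Du)\).

For \(x_0\in\overline\Omega\) and \(y_0=Du(x_0)\), let
\[
 S_h(x_0)=\{x\in\Omega:u(x)<u(x_0)+y_0\cdot(x-x_0)+h\},
\]
and let \(S_h^*(x_0)\subset\Omega^*\) be the corresponding section of \(v\) at \(y_0\). To \emph{normalize at \(x_0\)} means to translate and subtract affine functions so that \(x_0=y_0=0\) and \(u(0)=v(0)=0\). We then write \(S_h,S_h^*\). In this situation \(u,v\ge0\), and \(u(x)+v(y)=x\cdot y\) when \(y=Du(x)\). Convexity, and in particular \(x\cdot Du(x)\le u(2x)-u(x)\), gives
\begin{equation}\label{inclusions}
 S_{\tau h}\subset\tau S_h\quad(\tau\ge1),\qquad
 Du(\tfrac12S_h)\subset S_h^*,\qquad Dv(\tfrac12S_h^*)\subset S_h .
\end{equation}
In particular \(|S_h|\ge ch^n\) for \(h\le1\). From \(u(x)\ge x\cdot\zeta-\overline v(\zeta)\) and Proposition~\ref{classical}, there are \(\sigma\in(0,1)\) and \(C_0\ge1\) with
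\begin{equation}\label{diameter}
 u(x)\ge c|x|^{1/\sigma}\ \text{ on }\overline\Omega,\qquad \diam S_h+\diam S_h^*\le C_0h^\sigma .
\end{equation}
We fix \(t_0\in(0,\frac12)\) such that \(C_0t_0^{\sigma/2}\le r_0\).

The next lemma is a form of the duality of sections in \cite{CafBdry2}. We prove it because we need dimensional constants.

\begin{lemma}\label{duality}
Normalize at any point, and let \(h\le t_0\). Then \(c_n\le\mu(S_h)/\nu(S_h^*)\le C_n\), and
\[
 |x\cdot y|\le C_nh\quad(x\in S_h,\ y\in S_h^*),\qquad |S_h|\,|S_h^*|\le C_nh^n .
\]
\end{lemma}

\begin{proof}
By \eqref{inclusions} and \eqref{Ainfty}, \(\mu(S_h)\ge\nu(\frac12S_h^*)\ge c_n\nu(S_h^*)\). The reverse bound is symmetric.

The other claims are invariant under \((x,y)\mapsto(Ax,A^{-t}y)\). By John's lemma we may assume \(B_2(z)\subset\frac12S_h\subset B_{2n}(z)\). Since \(0\le u\le h\) on \(B_2(z)\), we have \(Du(B_1(z))\subset G:=S_h^*\cap\overline B_h\). Hence
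\[
 \nu(G)\ge\mu(B_1(z))\ge c_n\mu(S_h)\ge c_n\nu(S_h^*),
\]
and \eqref{Ainfty} gives \(|G|\ge c_n|S_h^*|\). On the other hand, \(S_h^*\supset\frac12G+\frac12S_h^*\) contains at least \(c_nh^{-1}\diam S_h^*\) disjoint translates of \(\frac12G\). Thus \(\diam S_h^*\le C_nh\). Also \(\diam S_h\le8n\), and the closures of both sections contain \(0\).
\end{proof}

\section{An entropy monotonicity formula}\label{secmono}

Normalize at a point of \(\overline\Omega\). For \(0<t\le t_0\) put
\[
 U=\frac{u(x)}t,\quad V=\frac{v(y)}t,\quad
 Z=\int_\Omega e^{-U}\dd x,\quad Z^*=\int_{\Omega^*}e^{-V}\dd y,\quad \Phi(t)=\log\frac{ZZ^*}{t^n}.
\]
We regard \(P=Z^{-1}e^{-U}\dd x\) and \(P^*=(Z^*)^{-1}e^{-V}\dd y\) as probability measures on the graph \(\{y=Du(x)\}\), with expectations \(\E\) and \(\E^*\). On this graph \(U+V=x\cdot y/t\).

For \(G\ge0\) we have \(\int_\Omega Ge^{-U}=\int_0^\infty e^{-\tau}\int_{S_{\tau t}}G\dd x\dd\tau\). Together with \eqref{inclusions}, this gives
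\begin{equation}\label{layer}
 e^{-1}|S_t|\le Z\le C_n|S_t|,\qquad
 \E G\le\frac{e^2}{|S_t|}\int_1^\infty e^{-\tau}\int_{S_{\tau t}}G\dd x\dd\tau .
\end{equation}
By Lemma~\ref{duality},
\begin{equation}\label{Phibounds}
 \Phi(t)\le C_n,\qquad \Phi(t_0)\ge-C .
\end{equation}

Three nonnegative quantities enter the formula. The first is a boundary term. Since \(0\in\overline\Omega\), the outer normal \(\mathbf n\) satisfies \(x\cdot\mathbf n\ge0\). The divergence theorem for \(xe^{-U}\) yields
\[
 \cB:=n-\E(U+V)=\frac1Z\int_{\partial\Omega}x\cdot\mathbf n\,e^{-U}\dd\mathcal H^{n-1}\ge0 .
\]
In the same way \(\cB^*:=n-\E^*(U+V)\ge0\).

The second is the symmetrized relative entropy. Put
\[
 a=\log f(x)-(\log f)_{S_t},\qquad b=\log g(y)-(\log g)_{S_t^*}.
\]
Since \(\mathrm dy=(f/g)\dd x\) on the graph, there is a number \(k(t)\) such that
\begin{equation}\label{defw}
 w:=\log\frac{\mathrm dP^*}{\mathrm dP}=U-V+a-b+k(t).
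\end{equation}
Set \(J=\E^*w-\E w=\E[w(e^w-1)]\). Jensen's inequality and the bound \((e^{s/2}-1)^2\le s(e^s-1)\) give
\begin{equation}\label{Jfacts}
 -J\le\E w\le0\le\E^*w,\qquad \E(e^{w/2}-1)^2\le J .
\end{equation}

The third measures the densities. With \(q(s)=|s|(e^{4|s|}-1)\), let \(\kappa=(\E q(a)+\E^*q(b))^{1/2}\). Separating the cases \(|w|\ge4|s|\) and \(|w|<4|s|\), we find \(|s(e^w-1)|\le\frac14w(e^w-1)+q(s)\). Apply this to \((a,w)\) under \(P\) and to \((b,-w)\) under \(P^*\):
\begin{equation}\label{transfer}
 |\E^*a-\E a|\le\tfrac14J+\E q(a),\qquad |\E^*b-\E b|\le\tfrac14J+\E^*q(b).
\end{equation}

\begin{lemma}\label{kappalemma}
For \(t\le t_0\) we have \(\kappa^2\le C_n\omega(C_0t^{\sigma/2})^2+Ct\).
\end{lemma}

\begin{proof}
Put \(r=C_0t^{\sigma/2}\), and use \eqref{layer} with \(G=q(a)\). If \(1\le\tau\le t^{-1/2}\), then \(\diam S_{\tau t}\le r\). Since \(|S_{2h}|\le2^n|S_h|\),
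\[
 |(\log f)_{S_{\tau t}}-(\log f)_{S_t}|\le C_n\omega(r)(1+\log\tau).
\]
From \(q(s)\le4s^2e^{4|s|}\) and \eqref{JN} we obtain \(\fint_{S_{\tau t}}q(a)\le C_n\omega(r)^2\tau\), provided \(\eps_n\) is small. These \(\tau\) contribute at most \(C_n\omega(r)^2\).

For the remaining \(\tau\), Jensen's inequality gives
\[
 \int_\Omega q(a)\le e^{5|(\log f)_{S_t}|}\int_\Omega e^{5|\log f|}\le C|S_t|^{-1}.
\]
They contribute at most \(Ct^{-2n}e^{-1/\sqrt t}\le Ct\). The term \(\E^*q(b)\) is symmetric.
\end{proof}

Define
\[
 \cD(t)=\cB+\cB^*+J+\kappa^2,\qquad W(t)=\int_t^{t_0}\omega(C_0s^{\sigma/2})^2\frac{\mathrm ds}s .
\]

\begin{theorem}\label{monotonicity}
For \(0<t\le t_0\),
\begin{equation}\label{mono}
 -2t\Phi'(t)\ge\cB+\cB^*+\tfrac12J-\kappa^2 .
\end{equation}
For constant densities, \(-2t\Phi'=\cB+\cB^*+J\). In all cases,
\begin{equation}\label{budget}
 \int_t^{t_0}\cD(s)\frac{\mathrm ds}s\le C+C_nW(t).
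\end{equation}
\end{theorem}

\begin{proof}
Differentiating under the integrals, \(t\Phi'=\E U+\E^*V-n\). By the definition of \(\cB\) and \(\cB^*\),
\[
 2\E U=n-\cB+\E(U-V),\qquad 2\E^*V=n-\cB^*-\E^*(U-V).
\]
Hence, by \eqref{defw},
\[
 -2t\Phi'=\cB+\cB^*+(\E^*-\E)(U-V)=\cB+\cB^*+J+(\E^*-\E)(b-a).
\]
The last term vanishes for constant densities. In general \eqref{transfer} gives \eqref{mono}. It follows that \(\cD\le-4t\Phi'+3\kappa^2\). Integrate, and use \eqref{Phibounds} and Lemma~\ref{kappalemma}.
\end{proof}

\section{The shape of sections}\label{secshape}

We follow the width of \(S_t\) through the second moments of \(P\).

\begin{lemma}\label{drift}
For a unit vector \(\xi\), the function \(m(t)=t^{-1}\E(\xi\cdot x)^2\) satisfies
\[
 t(\log m)'\le C_n\bigl(\cD+\sqrt\cD\bigr).
\]
\end{lemma}

\begin{proof}
Let \(\chi=(\xi\cdot x)^2/\E(\xi\cdot x)^2\). Since \(P\) is log-concave, Borell's comparison of the moments of a linear function \cite{Borell} gives \(\E\chi^2\le C_n\). Differentiation gives
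\[
 t(\log m)'=\E[(\chi-1)U]-1.
\]
The divergence theorem for \(x\chi e^{-U}\), with \(x\cdot\mathbf n\ge0\), gives \(\E[\chi(U+V)]\le n+2\). Therefore \(\E[(\chi-1)(U+V)]\le2+\cB\), and
\[
 2t(\log m)'\le\cB+\E[(\chi-1)(U-V)]
 =\cB+\E[\chi(w+b)]-\E w-\E b-\E[(\chi-1)a].
\]
We bound the last four terms. First,
\[
 \tfrac12(w+b)\le e^{(w+b)/2}-1=e^{w/2}(e^{b/2}-1)+(e^{w/2}-1).
\]
The two summands have \(L^2(P)\) norms at most \(\kappa\) and \(\sqrt J\). So \(\E[\chi(w+b)]\le C_n(\kappa+\sqrt J)\). Next, \(-\E w\le J\) by \eqref{Jfacts}. Since \(s^2\le q(s)\), \eqref{transfer} gives \(|\E b|\le\kappa+\frac14J+\kappa^2\). For the same reason \(|\E[(\chi-1)a]|\le C_n\kappa\).
\end{proof}

\begin{proposition}\label{shape}
For suitable constants, put \(\Gamma(t)=C+C_n\sqrt{(C+W(t))\log(1/t)}\). Normalize at any point of \(\overline\Omega\). Then for \(t\le t_0\) and \(|\xi|=1\),
\[
 \sqrt t\,e^{-\Gamma(t)}\le\sup_{x\in S_t}|\xi\cdot x|\le\sqrt t\,e^{\Gamma(t)} .
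\]
The same bounds hold for \(S_t^*\).
\end{proposition}

\begin{proof}
At \(t=t_0\) the density of \(P\) is at least \(c\) on \(\Omega\), so \(m(t_0)\ge c\). Integrate Lemma~\ref{drift} from \(t\) to \(t_0\). The Cauchy--Schwarz inequality and \eqref{budget} give
\[
 -\log m(t)\le C+C_nW(t)+C_n\sqrt{(C+W(t))\log(1/t)}.
\]
The last term absorbs \(C_nW(t)\), because \(W(t)\le\log(1/t)\). By \eqref{layer} and \eqref{inclusions}, \(tm(t)\le C_n\sup_{S_t}(\xi\cdot x)^2\). This proves the lower bound for \(S_t\), and by symmetry for \(S_t^*\).

Given \(x\in S_t\setminus\{0\}\), take \(\xi=x/|x|\). Lemma~\ref{duality} gives \(|x|\sup_{S_t^*}|\xi\cdot y|\le C_nt\), and the upper bound follows.
\end{proof}

\begin{proof}[Proof of \eqref{modulus}]
Normalize at \(x'\), and let \(y=Du(x)\). We may assume that \(r\le c\) and \(|y|\ge r\). Then \(t=2r|y|\) lies in \([r^2,t_0]\), and \(v(y)\le x\cdot y<t\). Proposition~\ref{shape} gives \(|y|^2\le te^{2\Gamma(t)}\), so \(|y|\le2re^{2\Gamma(r^2)}\). A change of variable shows that \(W(r^2)\le\frac2\sigma\int_r^{r_0}\omega(s)^2\dd s/s\).
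\end{proof}

\section{Global \texorpdfstring{\(W^{2,p}\)}{W2p} estimates}\label{secSob}

In this section \(C\) and the meaning of ``small \(h\)'' may also depend on \(\eps\). Since \(W(h)\le\eps^2\log(1/h)\), Proposition~\ref{shape} shows that, for small \(h\) and at every base point,
\begin{equation}\label{power}
 e^{2\Gamma(h)}\le Ch^{-C_n\eps},\qquad S_h\cup S_h^*\subset B_{h^{1/3}} .
\end{equation}
We first check the usual properties of interior sections, with dimensional constants.

\begin{lemma}\label{interior}
Let \(h\) be small and \(d(x_0)\ge h^{1/10}\). Normalize at \(x_0\). Then \(S_h\Subset\Omega\) and
\begin{equation}\label{balanced}
 -S_h\subset C_nS_h,\qquad Du(S_h)\subset S^*_{C_nh}.
\end{equation}
Moreover, there is \(\lambda>0\) with
\begin{equation}\label{detosc}
 c_n\le\frac{\lambda|S_h|^2}{h^n}\le C_n,\qquad
 \fint_{S_h}\bigl|(\lambda^{-1}\det D^2u)^{1/n}-1\bigr|^n\le(C_n\eps)^n .
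\end{equation}
\end{lemma}

\begin{proof}
That \(S_h\Subset\Omega\) follows from \eqref{power}. Let \(S_h^\circ\) be the polar body, and let \(y\in hS_h^\circ\). The function \(x\cdot y-u(x)\) vanishes at \(0\) and is nonpositive on \(\partial S_h\). So it has a maximum point in \(S_h\), where its value is less than \(h\). Thus
\begin{equation}\label{polar}
 hS_h^\circ\subset Du(S_h)\cap S_h^*.
\end{equation}
Lemma~\ref{duality} and the bipolar theorem give \(-S_h\subset\beta S_h\) with \(\beta=\beta(n)\ge1\). This argument applies to every compactly contained section of height at most \(t_0\).

Fix \(z\in S_h\setminus\{0\}\). Put \(\phi(s)=u(sz)\) and \(s_1=1+1/(2\beta)\), and choose \(s_0\in(0,s_1)\) with \(\phi'(s_0)=\phi(s_1)/s_1\). The section at \(s_0z\) of height \(s_0\phi'(s_0)-\phi(s_0)\) meets \(\R z\) in \(\{sz:0<s<s_1\}\). Its height is at most \(\phi(s_1)\le Ch^{1/3}\), so it lies in \(B_{Ch^{1/9}}\Subset\Omega\). The previous paragraph gives \(s_0\le\beta(s_1-s_0)\), that is, \(1-s_0\ge1/(2\beta+2)\). Now
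\[
 h>\phi(1)\ge(1-s_0)\frac{\phi(s_1)}{s_1},\qquad\text{so}\qquad
 v(Du(z))\le\phi'(1)\le\frac{\phi(s_1)}{s_1-1}<C_nh .
\]
This proves \eqref{balanced}.

Let \(K=S_h\) and \(K^*=S^*_{C_nh}\supset Du(K)\). By Lemma~\ref{duality} and \eqref{Ainfty}, \(\nu(K^*)\le C_n\mu(K)\). For \(G\ge0\), the Cauchy--Schwarz inequality and \eqref{Ainfty} yield
\[
 \fint_KG(Du)\le C_n\Bigl(\frac1{\mu(K)}\int_{K^*}G^2\dd\nu\Bigr)^{1/2}\le C_n\Bigl(\fint_{K^*}G^4\Bigr)^{1/4}.
\]
Take \(G=\exp(c_n|\log g-(\log g)_{K^*}|/\eps)\) and \(\log\lambda=(\log f)_K-(\log g)_{K^*}\). With \eqref{JN} we obtain
\[
 \fint_K\exp\Bigl(\frac{c_n}\eps\bigl|\log(\lambda^{-1}\det D^2u)\bigr|\Bigr)\le C_n .
\]
This gives the second part of \eqref{detosc}, and shows that \(\lambda|K|\) is comparable to \(|Du(K)|\). The latter is comparable to \(h^n/|K|\), by \eqref{polar} and Lemma~\ref{duality}.
\end{proof}

For a section \(S_H\) as in Lemma~\ref{interior}, John's lemma and \eqref{balanced} provide a linear map \(A\) such that
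\begin{equation}\label{rescale}
 \tilde u(z)=H^{-1}u(Az),\qquad \tilde S_\theta=\{\tilde u<\theta\}
 \qquad\text{satisfy}\qquad B_1\subset\tilde S_1\subset B_{C_n}.
\end{equation}
The rescaled constant \(\tilde\lambda=\lambda H^{-n}(\det A)^2\) lies in \([c_n,C_n]\). By Proposition~\ref{shape},
\begin{equation}\label{Abound}
 D^2u=HA^{-t}D^2\tilde u\,A^{-1},\qquad H\|A^{-1}\|^2\le C_ne^{2\Gamma(H)} .
\end{equation}

\begin{proof}[Proof of \eqref{hessian}]
Choose \(r_0\) with \(\omega(r_0)\le\eps=\eps_n\), and rescale at \(x\) with \(H=\min\{c,d(x)^{10}\}\). Since \(\|A\|\le1\) and \(Du\) is H\"older continuous, \(\log\det D^2\tilde u\) has bounded H\"older norm in \(\tilde S_1\). The interior \(C^{2,\alpha}\) estimate \cite{CafW2p} gives \(\|D^2\tilde u(0)\|\le C\). Now use \eqref{Abound}, noting that \(W\) is bounded.
\end{proof}

The linear dependence on \(\eps\) in the next lemma is what produces the order \(1/p\).

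\begin{lemma}\label{threequarters}
There is \(\Lambda=\Lambda(n)\) with the following property. If \(h\) is small and \(d(x_0)\ge h^{1/20}\), then for some number \(M\le Ch^{-\Lambda\eps}\) the set
\[
 G_h(x_0)=\{x\in S_h(x_0):e^{-\Lambda\eps}M\le\|D^2u(x)\|\le e^{\Lambda\eps}M\}
\]
has measure at least \(\frac34|S_h(x_0)|\).
\end{lemma}

\begin{proof}
Normalize at \(x_0\). Lemma~\ref{interior} applies at all heights \(H\le\sqrt h\). Let
\[
 \delta(H)=H^{-1}\inf_Q\sup_{S_H}|u-Q|\le1,
\]
where \(Q\) ranges over polynomials of degree at most two.

\smallskip\noindent\emph{Step 1: decay of \(\delta\).}
Rescale as in \eqref{rescale}. Let \(\varphi\) be the convex solution of \(\det D^2\varphi=\tilde\lambda\) in \(\tilde S_1\) with \(\varphi=1\) on the boundary. Where \(D^2(\tilde u-\varphi)\) is semidefinite, Minkowski's determinant inequality gives
\[
 |\det D^2(\tilde u-\varphi)|\le\bigl|(\det D^2\tilde u)^{1/n}-\tilde\lambda^{1/n}\bigr|^n.
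\]
Hence \(|\tilde u-\varphi|\le C_n\eps\), by \eqref{detosc} and the Alexandrov--Bakelman--Pucci estimate \cite[Lemma~9.2]{GT}.

By the interior estimates of Pogorelov and Calabi (see \cite[Chapter~3]{Fig}), \(c_nI\le D^2\varphi\le C_nI\) and \(|D^3\varphi|\le C_n\) in \(B_{1/2}\). For any \(Q\), the first derivatives of \(\varphi-Q\) are annihilated by \(\varphi^{ij}\partial_{ij}\), where \((\varphi^{ij})=(D^2\varphi)^{-1}\). Schauder estimates and interpolation \cite[Chapter~6]{GT} therefore give \(\sup_{B_{1/4}}|D^3\varphi|\le C_n\sup_{B_{1/2}}|\varphi-Q|\). If \(T\) is the second order Taylor polynomial of \(\varphi\) at \(0\), we conclude that
\begin{equation}\label{taylor}
 |\tilde u-T|\le C_n\eps+C_n(\delta(H)+\eps)|z|^3\qquad\text{in }B_{1/4}.
\end{equation}
For \(z\in\tilde S_\theta\cap B_{1/2}\) we have
\[
 c_n|z|^2\le\varphi(z)+\varphi(0)-2\varphi(z/2)\le\theta+C_n\eps.
\]
Since \(\tilde S_\theta\) is connected, \(\tilde S_\theta\subset B_{C_n\sqrt\theta}\) whenever \(\eps\le\theta\le c_n\). Fix \(\theta=\theta(n)\) small, and then take \(\eps_n\le\theta\). We obtain \(B_\theta\subset\tilde S_\theta\subset B_{1/16}\) and, from \eqref{taylor},
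\[
 \delta(\theta H)\le\tfrac12\delta(H)+C_n\eps .
\]
Iterating through the heights \(h\theta^{-j}\le\sqrt h\) gives \(\delta(h/\theta)\le C_n\eps\) for small \(h\).

\smallskip\noindent\emph{Step 2: the Hessian.}
Now take \(H=h/\theta\). By \eqref{taylor}, \(|\tilde u-T|\le C_n\eps\) in \(B_{1/4}\). Let \(L=\varphi^{ij}(0)\partial_{ij}\). The arithmetic--geometric mean inequality gives
\[
 L(\tilde u-T)\ge n\bigl((\tilde\lambda^{-1}\det D^2\tilde u)^{1/n}-1\bigr).
\]
So the negative part of \(L(\tilde u-T)\) has \(L^1\) norm at most \(C_n\eps\). Integrating against a cutoff function, we get \(\|L(\tilde u-T)\|_{L^1(B_{1/8})}\le C_n\eps\). Split \(\tilde u-T\) in \(B_{1/8}\) into a Newtonian potential and an \(L\)-harmonic function. The weak \((1,1)\) Calder\'on--Zygmund inequality then gives
\[
 |\{z\in B_{1/16}:\|D^2\tilde u-D^2T\|>s\}|\le C_n\eps/s\qquad(s>0).
\]
Thus \(e^{-C_n\eps}D^2T\le D^2\tilde u\le e^{C_n\eps}D^2T\) on three quarters of \(\tilde S_\theta\). Take \(M=H\|A^{-t}D^2T\,A^{-1}\|\), and use \eqref{Abound} and \eqref{power}.
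\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let \(\eps=\eps_n/p\), and consider the open sets
\[
 E_k=\{x\in\Omega:\|D^2u(x)\|>e^{2\Lambda\eps k}\}.
\]
Fix a large \(k\), and let \(E'=\{x\in E_{k+1}:d(x)\ge e^{-k/20}\}\). Then \(|E_{k+1}\setminus E'|\le Ce^{-k/20}\).

Let \(x\in E'\). Lemma~\ref{threequarters} applies at \(x\) for all \(h\le e^{-k}\). When \(h=e^{-k}\), we have \(\|D^2u\|\le Ce^{\Lambda\eps(k+1)}\) on \(G_h(x)\). For large \(k\), the proportion of \(S_h(x)\) occupied by \(E_{k+1}\) is therefore at most \(1/4\). This proportion is continuous in \(h\) and tends to \(1\) as \(h\to0\). So it equals \(1/2\) at some height \(h_x<e^{-k}\). Then \(G_{h_x}(x)\) meets \(E_{k+1}\), and consequently lies in \(E_k\). Hence
\begin{equation}\label{gain}
 |S_{h_x}(x)\cap(E_k\setminus E_{k+1})|\ge\tfrac14|S_{h_x}(x)| .
\end{equation}

By the Vitali selection, there is a disjoint subfamily of these sections such that each \(S_{h_{x'}}(x')\) meets a selected \(S_{h_x}(x)\) with \(h_{x'}\le2h_x\). We claim that \(x'\in S_{C_nh_x}(x)\). Let \(z\) be a common point. By Legendre duality,
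\[
 z\in S_h(x)\quad\Longleftrightarrow\quad Du(x)\in S_h^*(z).
\]
Thus \(Du(x),Du(x')\in S^*_{2h_x}(z)\). The same equivalence and \eqref{balanced} give \(x,x'\in S_{C_nh_x}(z)\). Lemma~\ref{duality} at \(z\) yields \((x'-x)\cdot(Du(x')-Du(x))\le C_nh_x\), and the claim follows by convexity.

Since \(|S_{C_nh}|\le C_n^n|S_h|\), summing \eqref{gain} over the subfamily gives
\[
 |E_{k+1}|\le C_n\bigl(|E_k|-|E_{k+1}|\bigr)+Ce^{-k/20}.
\]
It follows that \(|E_k|\le Ce^{-\gamma_nk}\), with \(\gamma_n>0\) depending only on \(n\). Neither \(\gamma_n\) nor \(\Lambda\) changes when \(\eps_n\) is decreased, so we may assume \(2\Lambda\eps_n<\gamma_n\). Then
\[
 \int_\Omega\|D^2u\|^p\le|\Omega|+\sum_{k\ge0}e^{2\Lambda\eps_n(k+1)}|E_k|\le C.\qedhere
\]
\end{proof}

\section{Lower bounds}\label{seclower}

Here the densities are constant and \(r_0=1/2\). Thus \(a=b=0\), and \eqref{budget} becomes
\begin{equation}\label{finite}
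 \int_0^{t_0}\cD(t)\frac{\mathrm dt}t\le C .
\end{equation}
Our domains are bounded intersections of \(\{x_1+x_2<1\}\) with open convex cones contained in \(\{x_1,x_2>0\}\). We write \(\partial'\Omega\) for the part of \(\partial\Omega\) where \(x_1+x_2<1\), and we use the divergence free field \(X(x)=x_1e_1-x_2e_2\).

\begin{lemma}\label{flux}
Suppose that \(x_1y_1+x_2y_2\le2x\cdot y\) on \(\Omega\times\Omega^*\), and that \(X\) is tangent to \(\partial'\Omega^*\). Then \(Du(0)=0\). With the normalization at \(0\),
\[
 \Bigl|\frac1Z\int_{\partial'\Omega}X\cdot\mathbf n\,e^{-U}\dd\mathcal H^{n-1}\Bigr|\le C\bigl(\cD+\sqrt\cD\bigr)\qquad(t\le t_0).
\]
\end{lemma}

\begin{proof}
The hypothesis implies \(x\cdot y\ge0\) on \(\overline\Omega\times\overline{\Omega^*}\). So \(\bar x=Dv(0)\) satisfies \(\bar x\cdot(Du(\bar x)-Du(0))=-\bar x\cdot Du(0)\le0\). The strict convexity in \eqref{diameter} forces \(\bar x=0\).

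Let \(N=(x_1y_1-x_2y_2)/t\), so that \(N=X(x)\cdot DU=X(y)\cdot DV\) on the graph. Apply the divergence theorem to \(Xe^{-U}\) on \(\Omega\) and to \(Xe^{-V}\) on \(\Omega^*\). On the face \(x_1+x_2=1\) we have \(|X\cdot\mathbf n|\le x\cdot\mathbf n\). Hence the quantity to be estimated is at most \(|\E N|+\cB\), and \(|\E^*N|\le\cB^*\). It remains to compare \(\E N\) with \(\E^*N\).

We have \(|N|\le2(U+V)\). Since \(|\E(U-V)|\le n\) and \(|\E^*(U-V)|\le n\), \eqref{defw} and \eqref{Jfacts} give \(|k(t)|\le n\). Thus \(U+V\le2\min\{U,V\}+|w|+n\), and
\[
 |\E^*N-\E N|\le C\,\E\bigl[(1+\min\{U,V\})\,(1+e^{w/2})\,|e^{w/2}-1|\bigr]+CJ .
\]
By \eqref{layer}, \(\E U^2+\E^*V^2\le C\). The Cauchy--Schwarz inequality and \eqref{Jfacts} bound the right side by \(C(\sqrt J+J)\).
\end{proof}

In this setting, let \(x(t)\) be a point of \(\{x\in\overline\Omega:u\ge t\}\) nearest to \(0\), and put \(\rho=|x(t)|\). Then \(\Omega\cap B_\rho\subset S_t\) and \(t\le\rho|Du(x(t))|\). Together with Lemma~\ref{duality}, this gives
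\begin{equation}\label{rho}
 \frac{|Du(x(t))|}{|x(t)|}\ge\frac t{\rho^2},\qquad \rho\ge ct,\qquad |S_t|\le Ct^{n/2}.
\end{equation}

We now define the examples in \(\R^3\). Let \(\phi\in C^2(\R)\) satisfy
\begin{equation}\label{phi}
 -1\le\phi\le0,\qquad 0\le\phi'\le\tfrac18,\qquad|\phi''|\le\tfrac18 .
\end{equation}
On the triangle \(\Delta=\{x_1,x_2>0,\ x_1+x_2<1\}\) put \(s=\log(x_1/x_2)\) and \(\psi=\sqrt{x_1x_2}\,e^{\phi(s)}\). This function is homogeneous of degree one, and \(x_1^2\psi_{11}=(\phi'^2+\phi''-\frac14)\psi\le0\). So it is concave, and the domains
\[
 \Omega=\{(x_1,x_2)\in\Delta,\ |x_3|<\psi\},\qquad
 \Omega^*=\{(y_1,y_2)\in\Delta,\ |y_3|<\tfrac12\sqrt{y_1y_2}\}
\]
are convex. Their radii are bounded above and below independently of \(\phi\).

\begin{proposition}\label{example}
There is an absolute constant \(C_1\) with the following property. If \(\phi'\ge\eta>0\) on \([-L,L]\), then \(Du(0)=0\), and some \(x\in\overline\Omega\) satisfies
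\[
 |x|\ge e^{-C_1/\eta^2},\qquad |Du(x)|\ge C_1^{-1}e^{L/3}|x| .
\]
\end{proposition}

\begin{proof}
On \(\Omega\times\Omega^*\) we have \(|x_3y_3|\le\frac14(x_1y_1+x_2y_2)\), and \(y_1y_2\) is constant along \(X\). So Lemma~\ref{flux} applies, and also \(x_3y_3\le\frac15x\cdot y\). By uniqueness, \(u\) is even in \(x_3\).

Define a measure on \(\Delta\) by
\[
 \mathrm d\beta=2Z^{-1}\psi\,e^{-U(x_1,x_2,\psi)}\dd x_1\dd x_2 .
\]
Since \(u\) is even and convex in \(x_3\), \(\beta\) is dominated by the \((x_1,x_2)\)-marginal of \(P\). Integrating \(\partial_3(x_3e^{-U})\) over \(\Omega\), we find
\[
 \beta(\Delta)=1-\E[x_3y_3/t]\ge1-\tfrac15\E(U+V)\ge\tfrac25 .
\]
Since \(x_1\psi_1-x_2\psi_2=2\phi'\psi\), Lemma~\ref{flux} reads
\[
 \int_\Delta\phi'(s)\dd\beta\le C\bigl(\cD+\sqrt\cD\bigr).
\]
By \eqref{finite}, there is \(t\in[e^{-C/\eta^2},t_0]\) at which the right side is at most \(\eta/5\). For this \(t\) we have \(\beta\{|s|\le L\}\le1/5\). Hence the set \(\mathcal W=\{x_1,x_2>0,\ |s|>L\}\subset\R^3\) has \(P(\mathcal W)\ge1/5\).

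Let \(R=\sup_{S_t}|x|\). The convex set \(S_t\) contains a ball of radius \(c\rho\), so \(|S_t|\ge c\rho^2R\). By \eqref{rho}, \(R/\rho\le C(t/\rho^2)^{3/2}\). The set \(\mathcal W\) consists of two wedges of angle at most \(e^{-L}\), and \(S_{\tau t}\subset B_{\tau R}\) for \(\tau\ge1\). So \eqref{layer} gives
\[
 \frac15\le P(\mathcal W)\le C\frac{e^{-L}R^3}{\rho^2R}\le Ce^{-L}\Bigl(\frac t{\rho^2}\Bigr)^3 .
\]
By \eqref{rho}, the point \(x=x(t)\) has both properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}\textup{(i)}]
Taking products with \((0,1)^{n-3}\), we may assume \(n=3\). For the first assertion use \(\phi(s)=\frac18(\tanh(s/k)-1)\), \(L=k\) and \(\eta=1/(24k)\). The resulting points satisfy \(\log(1/|x^k|)\le Ck^2\) and \(|Du_k(x^k)|\ge ce^{k/3}|x^k|\). They tend to \(0\) because \(\Omega^*\) is bounded. The assertion follows after discarding finitely many \(k\).

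For the second, let \(\delta_k=2^{-k-3}\), and choose \(L_k\ge k\) so large that \(\gamma(9C_1L_k^2/\delta_k^2)\le L_k/6\). The function
\[
 \phi(s)=\sum_{k\ge1}\delta_k\bigl(\tanh(s/L_k)-1\bigr)
\]
satisfies \eqref{phi}, and \(\phi'\ge\delta_k/(3L_k)\) on \([-L_k,L_k]\) for every \(k\). Proposition~\ref{example} gives points \(x^k\to0\) with \(\gamma(\log(1/|x^k|))\le L_k/6\) and \(|Du(x^k)|\ge ce^{L_k/3}|x^k|\).
\end{proof}

In the second assertion, \(o(\sqrt s)\) cannot be replaced by \(c\sqrt s\). At a fixed point of a fixed domain, \eqref{finite} gives \(\int_t^{t_0}\sqrt{\cD(s)}\dd s/s=o(\sqrt{\log(1/t)})\), and the argument of Section~\ref{secshape} improves accordingly.

\section{Constant densities in the plane}\label{secplane}

\begin{proof}[Proof of Theorem~\ref{thmC}\textup{(ii)}]
For the lower bound take \(\Omega^*=\Delta\) and \(\Omega=\Delta\cap\{x_1<x_2\}\). The field \(X\) is tangent to the axes, and \(X\cdot\mathbf n=|x|\) on the diagonal side of \(\Omega\). By \eqref{layer} and \eqref{rho}, \(Z\le Ct\). So Lemma~\ref{flux} gives \(\rho^2/t\le C(\cD+\sqrt\cD)\). By \eqref{finite}, \(\cD(t)\le1/\log(1/t)\) along a sequence \(t\to0\). The claim now follows from \eqref{rho}.

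For the upper bound, approximation and scaling allow us to assume that the domains are smooth, uniformly convex and of equal area. Then \(u\in C^\infty(\overline\Omega)\) by \cite{Del,Urbas}, and \(\det D^2u=1\). Let \(x_*\) be the center of a largest disc in \(\Omega\). Fix \(x_0\in\Omega\setminus\{x_*\}\), and rotate so that \(D^2u(x_0)\) is diagonal with \(u_{11}\ge u_{22}\). Put
\[
 \ell=\tfrac12\log(u_{11}/u_{22}),\qquad \vartheta=\arctan u_{12}.
\]
Then \(\ell(x_0)=\log\|D^2u(x_0)\|\), and \(|\ell(x_*)|\le C\) by \eqref{hessian}.

With \(y=Du(x)\), set \(z_1=x_1+iy_2\) and \(z_2=y_1+ix_2\). The equation gives
\[
 \mathrm dz_2=\frac{1-iu_{12}}{u_{22}}\dd z_1=e^{\ell-i\vartheta}\dd z_1,\qquad
 |\mathrm dz_1|^2=u_{22}\sum u_{jk}\dd x_j\dd x_k .
\]
The map \(z=z_1+z_2=x+Du(x)\) expands distances, and maps \(\Omega\) onto a smooth Jordan domain. By the displayed identities it is conformal for the metric \(D^2u\), and \(\ell-i\vartheta\) is a holomorphic function of \(z\). Map \(z(\Omega)\) conformally onto the strip \(\{\zeta=s+i\tau:0<\tau<1\}\), so that \(x_*\) and \(x_0\) correspond to \(i/2\) and \(L+i/2\) for some \(L>0\). We shall prove that
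\begin{equation}\label{planar}
 L\le C(1+|\log d(x_0)|)^2,\qquad \ell(x_0)\le98\log(L+1)+C .
\end{equation}
These two bounds give the theorem.

\smallskip\noindent\emph{Step 1: the length \(L\).}
Regard \(\phi=\min\{s_+,L\}\) as a function on \(\Omega\). By conformal invariance, \(e_\phi=u^{jk}\phi_j\phi_k\) has integral \(L\). Suppose that \(K\subset\Omega\) is convex and that \((x-x')\cdot(Du(x)-Du(x'))\le C|K|\) on \(K\times K\). The Cauchy--Schwarz inequality along a segment gives
\[
 |\phi(x)-\phi(x')|^2\le C|K|\int_0^1e_\phi\bigl((1-\theta)x+\theta x'\bigr)\dd\theta .
\]
For independent uniform points \(x,x'\in K\), the point \((1-\theta)x+\theta x'\) has density at most \(4/|K|\). Hence \(\fint_K|\phi-\phi_K|^2\le CL\).

This applies to \(K=\Omega\). After normalizing at \(x_0\), it also applies to \(K=\frac12S_h\) for \(h\le t_0\). Indeed, \(\Phi(h)\ge\Phi(t_0)\) by Theorem~\ref{monotonicity}, so \eqref{layer} and Lemma~\ref{duality} give \(|S_h|\ge ch\). The required inequality then follows from \eqref{inclusions} and Lemma~\ref{duality}.

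Start from \(\Omega\), pass to \(\frac12S_{t_0}\), and halve \(h\) repeatedly. These sets are nested, and consecutive ones have comparable areas. So \(\phi_K\) changes by at most \(C\sqrt L\) at each step. By \eqref{diameter}, after \(C(1+|\log d(x_0)|)\) steps we have \(|z-z(x_0)|\le d(x_0)/2\) on \(K\). The function \(\zeta\) is holomorphic in \(B_{d(x_0)}(z(x_0))\) with bounded imaginary part, so \(|\phi-L|\le C\) on this \(K\). Thus
\[
 |\phi_\Omega-L|\le C+C(1+|\log d(x_0)|)\sqrt L .
\]
The same argument at \(x_*\) gives \(\phi_\Omega\le C+C\sqrt L\). The first bound in \eqref{planar} follows.

\smallskip\noindent\emph{Step 2: the boundary condition.}
For \(x\in\partial\Omega\), let \(p\) be the slope of the tangent to \(\partial\Omega\) at \(x\), and \(q\) the slope of the normal to \(\partial\Omega^*\) at \(Du(x)\). As \(x\) goes once counterclockwise around \(\partial\Omega\), each slope increases through \(\R\cup\{\infty\}\) twice. We ignore the finitely many points where a slope is \(0\) or \(\infty\). Since \(D^2u\) maps tangents to tangents, \(u_{11}+(p+q)u_{12}+pq\,u_{22}=0\). With \(\hat p=pe^{-\ell}\), \(\hat q=qe^{-\ell}\) and \(\eta=\sin\vartheta\), this becomes
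\[
 (\hat p+\eta)(\hat q+\eta)=\eta^2-1<0 .
\]
Suppose \(\eta>0\) and, say, \(\hat p<-\eta<\hat q\). Either \(\eta<|\hat p|\le2/\eta\), or the identity forces \(-\eta<\hat q<-\eta/2\). In both cases some \emph{negative} slope \(r\in\{p,q\}\) satisfies
\begin{equation}\label{angle}
 |\vartheta|\le\tfrac\pi2|\eta|\le\pi e^{-|\ell-\log|r||}.
\end{equation}
If \(\eta<0\), then by symmetry \eqref{angle} holds for some \emph{positive} slope.

In the strip, let \(m(s)=\int_0^1\ell(s+i\tau)\dd\tau\). The Cauchy--Riemann equations give \(m'(s)=\vartheta(s)-\vartheta(s+i)\). Increasing \(s\) moves counterclockwise on the lower edge, so \(\log|r|\) decreases there for negative slopes \(r\). On the upper edge the motion is clockwise, so \(\log|r|\) decreases for positive slopes. On each edge, each of \(p,q\) has a prescribed sign on at most three intervals. Consequently there are intervals \(I_j\), possibly empty, decreasing functions \(\lambda_j:I_j\to\R\), and numbers \(\tau_j\in\{0,1\}\) such that
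\begin{equation}\label{mprime}
 m'(s)\le\pi\sum_{j=1}^{12}\mathbf 1_{I_j}(s)\,e^{-|\ell(s+i\tau_j)-\lambda_j(s)|/2}\qquad\text{for a.e. }s.
\end{equation}

Since \(|\vartheta|<\pi/2\), we have \(|\nabla\ell|\le C/\min\{\tau,1-\tau\}\). Hence \(|m(s)-\ell(s_0+i/2)|\le C\) for \(|s-s_0|\le1\). The functions \(e^{\pm\ell/2}\cos(\vartheta/2)\) are bounded, harmonic and comparable to \(e^{\pm\ell/2}\). Their Poisson representations at the points \(s_0+i/2\), \(s_0=0,1,\dots\), give
\begin{equation}\label{zygmund}
 \int_0^Le^{|\ell(s+i\tau_j)-m(s)|/2}\dd s\le C(L+1).
\end{equation}

\smallskip\noindent\emph{Step 3: a slow interval.}
Put \(H=(m(L)-m(0))/49\), so that \(\ell(x_0)\le49H+C\). We may assume \(H\ge1\). Let \(m_k=m(0)+kH\). For \(1\le k\le49\), let \(T_k\subset[0,L]\) be the interval that ends when \(m\) first reaches \(m_k\), and begins at the last earlier time at which \(m=m_{k-1}\). These intervals are ordered by \(k\), and \(m_{k-1}\le m\le m_k\) on \(T_k\).

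Say that \(j\) is active at \(k\) if \(|\lambda_j-m|\le H\) somewhere in \(T_k\cap I_j\). If \(j\) is active at \(k\) and at \(k'>k\), the monotonicity of \(\lambda_j\) gives \(m_{k'-1}-H\le m_k+H\), so \(k'\le k+3\). Each \(j\) is therefore active at no more than four indices. Since \(49>4\cdot12\), there is \(k\) at which no \(j\) is active. For this \(k\), \eqref{mprime} and \eqref{zygmund} give
\[
 1\le H=\int_{T_k}m'\dd s\le C(L+1)e^{-H/2}.
\]
This proves the second bound in \eqref{planar}.
\end{proof}

\end{document}
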